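\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathsf{T}}
\numberwithin{equation}{section}

\title{Conductivity in harmonic crystals with momentum exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a $d$-dimensional harmonic crystal of length $N$ with fixed ends, held between two heat baths, in which neighboring atoms exchange their momenta at random times with rate $\gamma$. Our concern is the heat current in the nonequilibrium steady state. We find its asymptotics, with exact constants, together with the temperature profile, in every dimension and for every aspect ratio. For a cube without pinning, the conductivity grows like an explicit multiple of $\sqrt N$ when $d=1$ and like $\log N/(8\pi\gamma)$ when $d=2$. When $d\ge3$, or in the presence of pinning, Fourier's law holds with the Green--Kubo coefficient. The case $d=1$ proves the formulas predicted by Lepri, Mej\'ia-Monasterio and Politi. The proof expresses the current through a minimum principle and then as a truncated spectral sum. When $d=2$ a window of long waves carries the logarithm, as long flights do when Chumley, Feres and Zhang compute logarithmically divergent diffusivities in channels.
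\end{abstract}

\section{Introduction and general definitions}

This section describes the question, recalls what is known about it, and defines the model. Precise results are given in Section \ref{sec:current}.

\subsection{A heat flow experiment and the main question}\label{sec:experiment}

Suppose that two opposite faces of a crystal of length $N$ are kept at temperatures $T_L\neq T_R$. After a long time a steady current $J_N$ per unit area flows between them, and the experimenter reports the \emph{conductivity}
\[
\kappa_N=\frac{NJ_N}{T_L-T_R}.
\]
Fourier's law asserts that $\kappa_N$ has a finite limit. For crystals whose dynamics conserves momentum, the law is expected to hold in dimension $3$, to fail by a logarithm in dimension $2$, and to fail by a power of $N$ in dimension $1$. (See \cite{BLR,LLP}. A purely harmonic crystal conducts ballistically \cite{RLL}.) The main question is whether this picture can be derived, for the experiment just described, from a microscopic model.

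The standard test case was introduced by Basile, Bernardin and Olla \cite{BBO1,BBO2}. It is a harmonic crystal perturbed by a noise that conserves energy and momentum. They found the expected dependence on dimension for the \emph{Green--Kubo} coefficient, which is computed in equilibrium and without baths. For the chain with random exchanges of momenta, fixed ends and baths, Lepri, Mej\'ia-Monasterio and Politi \cite{LMP} obtained explicit formulas for the steady current and profile by a nonrigorous continuum approximation. (See also \cite{DLLMP,KBSKD}.)

The rigorous results closest to ours concern evolution in time. Jara, Komorowski and Olla \cite{JKO} derived a fractional heat equation for the infinite chain, and Komorowski and Olla \cite{KO} did so for a chain with free ends and baths. Basile \cite{Basile} proved logarithmic superdiffusion for the two-dimensional kinetic equation. Fourier's law in the steady state is known for bulk noises that destroy momentum \cite{BLL,BO}. For a noise that conserves momentum, we know of no earlier proof of the asymptotics of $\kappa_N$ in any of the three regimes. We give one here for the exchange noise.

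The case $d=2$ parallels the work of Chumley, Feres and Zhang \cite{CFZ} on gas flow in channels. There the free flights have infinite variance. Extending the method of Kipnis and Varadhan \cite{KV}, they truncate the flights and write the diffusivity as an integral over the spectrum of a self-adjoint operator. They then show that a window of very long flights carries the whole answer. We use no theorem of \cite{CFZ}, but we use the idea of such a window when $d=2$, with long sound waves in the role of grazing trajectories. Our main ingredient is a self-adjoint problem, although the dynamics of the crystal is not reversible. It is supplied by Proposition \ref{prop:min}.

\subsection{The crystal and its steady state}

The sites of the crystal form the set
\[
\Omega=\{1,\dots,N\}\times(\mathbb Z/M\mathbb Z)^{d-1},\qquad N\ge2,\quad M\ge3 .
\]
When $d=1$ the second factor is absent. Each site $x$ carries a real displacement $q_x$ and a real momentum $p_x$. We fix an exchange rate $\gamma>0$, a friction $\lambda>0$ and a pinning $\nu\ge0$.

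Let $(e_x)$ be the standard basis of $\mathbb R^\Omega$. An \emph{interior bond} is a pair $b=\{x,x'\}$ of nearest neighbors; for it we put $u_b=e_{x'}-e_x$ and $w_b=\gamma$. To each site $x$ with $x_1\in\{1,N\}$ we also attach a \emph{boundary bond} $b$, with $u_b=e_x$ and $w_b=\lambda$. Summing over bonds of both kinds, define the positive definite matrices
\[
\Phi=\nu^2I+\sum_b u_bu_b^\T,\qquad \Gamma=\sum_b w_b\,u_bu_b^\T .
\]
The energy is $\frac12(|p|^2+q^\T\Phi q)$. This describes unit springs, with rigid walls at $x_1=0$ and $x_1=N+1$.

\begin{definition}[Crystal with momentum exchange]
Each interior bond has a Poisson clock of rate $\gamma$. When it rings, the momenta at its two ends are exchanged. Between exchanges, $dq=p\,ds$ and
\[
dp_x=-(\Phi q)_x\,ds+\mathbf 1_{\{x_1\in\{1,N\}\}}\bigl(-\lambda p_x\,ds+\sqrt{2\lambda T_x}\,dB_x\bigr),
\]
where $T_x=T_L$ for $x_1=1$ and $T_x=T_R$ for $x_1=N$. The clocks and the Brownian motions $B_x$ are all independent.
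\end{definition}

\begin{proposition}\label{prop:steady}
For all $T_L,T_R\ge0$ the process has a unique stationary law. Its second moments are finite and depend linearly on $(T_L,T_R)$. If $T_L=T_R=T$, then $\E p_x^2=T$ for all $x$.
\end{proposition}

The proof is in Section \ref{sec:props}. From now on $\E$ refers to this law. The \emph{temperature} at $x$ is $\E p_x^2$. The \emph{current} is the power delivered by the left bath, per site of the left face:
\[
J_N=\frac{\lambda}{M^{d-1}}\sum_{x:\,x_1=1}\bigl(T_L-\E p_x^2\bigr).
\]

\section{Stationary current and conductivity}\label{sec:current}

\subsection{Phonon flights and a minimum principle}

We begin with a heuristic picture, which is not used in the proofs. Put $\varphi(k)=\sum_{r=1}^d4\sin^2(k_r/2)$. A wave with wave vector $k$ has frequency $\sqrt{\varphi(k)+\nu^2}$ and loses its energy at rate $\gamma\varphi(k)$. Adding the direct contribution of the exchanges gives the Green--Kubo coefficient
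\begin{equation}\label{eq:GK}
\kappa=\frac\gamma2+\frac1\gamma\int_{[-\pi,\pi]^d}\frac{\sin^2k_1}{\varphi(k)\,(\varphi(k)+\nu^2)}\,\frac{dk}{(2\pi)^d}.
\end{equation}
It is finite exactly when $\nu>0$ or $d\ge3$. For $\nu=0$ a long wave travels a distance of order $|k|^{-2}$ between collisions. If $d=2$, the proportion of flights longer than $r$ is then of order $r^{-2}$, as in the planar channels of \cite{CFZ}. This suggests truncating \eqref{eq:GK} at $|k|^2\approx1/N$.

The next proposition is exact, and it will produce this truncation by itself. We write $\langle A,B\rangle=\Tr A^\T B$, $\|A\|^2=\langle A,A\rangle$ and $[A,B]=AB-BA$. For a symmetric matrix $U$ and real numbers $t=(t_b)$ indexed by all the bonds, define
\begin{equation}\label{eq:E}
\mathcal E(U,t)=\sum_bw_b\,|(U-t_bI)u_b|^2+\max_{W^\T=-W}\Bigl\{\langle W,[\Phi,U]\rangle-\Tr(W^\T\Phi W\Gamma)\Bigr\}.
\end{equation}
This is a nonnegative quadratic form in $(U,t)$.

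\begin{proposition}[Minimum principle]\label{prop:min}
Let $T_L=1$ and $T_R=0$. Then
\[
M^{d-1}J_N=\min\mathcal E(U,t),
\]
where $t_b=1$ on the left boundary bonds, $t_b=0$ on the right boundary bonds, and all other variables are free. The unique minimizer is $U=\E pp^\T$, with $t_b=\frac12u_b^\T Uu_b$ on interior bonds.
\end{proposition}

See Section \ref{sec:props} for the proof. The $t_b$ act as temperatures of self-consistent reservoirs placed on the bonds; compare \cite{BLL,BLLO}. The saddle structure of \eqref{eq:E} is analogous to that of the Dirichlet principle for nonreversible Markov chains \cite{GL}.

\subsection{Conductivity, spectrum and temperature profile}

Let the width $M=M_N$ depend on $N$ in an arbitrary way. The only restriction is that $M_N\to\infty$ if $\nu>0$ and $d\ge2$. Define
\[
A_N=\begin{cases}\dfrac{\pi^{3/2}}{4\sqrt{2\gamma N}\,M^{d-1}}&\text{if }\nu=0,\\[2ex]0&\text{if }\nu>0,\end{cases}
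\qquad
B_N=\begin{cases}\dfrac{\pi^2\kappa}{2N}&\text{if }\nu>0\text{ or }d\ge3,\\[1.5ex]\dfrac{\pi\log N}{16\gamma N}&\text{if }\nu=0,\ d=2,\\[1.5ex]0&\text{if }\nu=0,\ d=1,\end{cases}
\]
and
\[
\ell_n=A_Nn^{3/2}+B_Nn^2,\qquad Z_N=\sum_{n\ge1\text{ odd}}\frac1{\ell_n}.
\]

\begin{theorem}[Current and profile]\label{thm:main}
Fix $d\ge1$, $\gamma,\lambda>0$, $\nu\ge0$ and $T_L\ne T_R$. As $N\to\infty$,
\[
J_N\sim\frac{T_L-T_R}{4Z_N},
\]
and, uniformly in $x\in\Omega$,
\[
\E p_x^2=\frac{T_L+T_R}2+\frac{T_L-T_R}{2Z_N}\sum_{n\ge1\text{ odd}}\frac1{\ell_n}\cos\frac{\pi nx_1}{N+1}+o(1).
\]
\end{theorem}

Notice that the friction $\lambda$ does not appear in the answer.

\subsection{Examples of conductivity for chains, sheets and blocks}

The following cases are read off from the theorem. We use $\sum_{n\text{ odd}}n^{-2}\cos\pi ns=\frac{\pi^2}8(1-2s)$ for $0\le s\le1$.

\smallskip\noindent\emph{The unpinned chain.} If $d=1$ and $\nu=0$, then
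\[
\kappa_N\sim\frac{\pi^{3/2}}{8(\sqrt8-1)\zeta(3/2)}\sqrt{\frac N\gamma}.
\]
The temperature at the macroscopic point $s\in[0,1]$ tends to
\[
\frac{T_L+T_R}2+\frac{\sqrt2\,(T_L-T_R)}{(\sqrt8-1)\zeta(3/2)}\sum_{n\text{ odd}}\frac{\cos\pi ns}{n^{3/2}}.
\]
These are the formulas predicted in \cite{LMP}.

\smallskip\noindent\emph{The unpinned sheet.} If $d=2$, $\nu=0$ and $M\gg\sqrt N/\log N$, then
\[
\kappa_N\sim\frac{\log N}{8\pi\gamma}.
\]
The limiting profile is linear, although Fourier's law fails.

\smallskip\noindent\emph{Blocks and pinned crystals.} Suppose that $\nu>0$, or that $d\ge3$ and $M^{d-1}\gg\sqrt N$. Then $\kappa_N\to\kappa$ and the limiting profile is linear.

\smallskip\noindent\emph{Ribbons and wires.} Let $\nu=0$. Suppose that $M\ll\sqrt N/\log N$ with $d=2$, or that $M^{d-1}\ll\sqrt N$ with $d\ge3$. Then the \emph{total} current $M^{d-1}J_N$ is asymptotic to that of a single chain, and the profile is that of the chain. At the critical widths both terms of $\ell_n$ contribute. This locates, for the present model, the dimensional crossover studied numerically in \cite{GY}.

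\smallskip
We treat only fixed ends. For a chain with free ends the answer is expected to depend on $\lambda$; see \cite{DLLMP,KO}.

\section{The limit theorem for the steady state}

By Proposition \ref{prop:steady} we may take $T_L=1$ and $T_R=0$. Write $J=J_N$, $L=N+1$ and $\eps_N=A_N+B_N$. The letters $c,C$ denote positive constants independent of $N$. Note that $c/N\le\eps_N\le C/\sqrt N$.

It suffices to prove the theorem along subsequences on which $A_N/\eps_N\to A$ and $B_N/\eps_N\to B$. We fix such a subsequence and put $\bar\ell_n=An^{3/2}+Bn^2\ge n^{3/2}$.

The rest of the paper is arranged as follows. Section \ref{sec:spectral} puts the minimum principle in spectral form. Section \ref{sec:outline} states five lemmas, and Section \ref{sec:proof} deduces the theorem from them. The first lemma is proved in Section \ref{sec:mult} and the other four in Section \ref{sec:lemmas}.

\subsection{Spectral form of the minimum principle}\label{sec:spectral}

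We first separate the transverse variables. Let $\theta$ range over $\frac{2\pi}M\mathbb Z^{d-1}\cap(-\pi,\pi]^{d-1}$, and let $\Av$ denote the uniform average over $\theta$. Put $\beta=\beta(\theta)=(\sum_r4\sin^2(\theta_r/2))^{1/2}$. When $d=1$ there is a single term, with $\beta=0$.

Longitudinal bonds are labeled by their midpoints $y\in Y=\{\frac12,\frac32,\dots,N+\frac12\}$. Let $u_y=e_{y+1/2}-e_{y-1/2}\in\mathbb R^N$, where $e_0=e_L=0$, and let $G$ be the matrix with columns $u_y$. Put $w_y=\lambda$ on $\partial Y=\{\frac12,N+\frac12\}$ and $w_y=\gamma$ elsewhere. The transverse Fourier transform splits $\Phi$ and $\Gamma$ into the blocks
\[
\Phi_\beta=GG^\T+(\beta^2+\nu^2)I,\qquad\Gamma_\beta=\sum_yw_yu_yu_y^\T+\gamma\beta^2I .
\]
Let $K^\lambda(W)=\Tr(W^\T\Phi_\beta W\Gamma_\beta)$. For a real symmetric $N\times N$ matrix $U$, a profile $h$ and $i\in\{0,1\}$, define
\begin{equation}\label{eq:fiber}
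\begin{split}
E^{\lambda,i}_\beta(U,h)={}&\sum_{y\in Y}w_y|(U-h(y)I)u_y|^2+i\gamma\beta^2\|U-\diag(h(1),\dots,h(N))\|^2\\
&+\max_{W^\T=-W}\bigl\{\langle W,[\Phi_\beta,U]\rangle-K^\lambda(W)\bigr\}.
\end{split}
\end{equation}
The middle term comes from the transverse bonds. When $i=0$, only the values of $h$ on $Y$ are needed.

Suppose that $h(\frac12)=1$ and $h(N+\frac12)=0$. In Proposition \ref{prop:min}, take $t_b$ to be the value of $h$ at the first coordinate of the midpoint of $b$, and take a matrix with real symmetric blocks $U_\beta$. The linear equation for the maximizer $W$ in \eqref{eq:E} is then solved block by block. Hence
\begin{equation}\label{eq:up}
J\le\Av E^{\lambda,1}_\beta(U_\beta,h).
\end{equation}

The true minimizer is invariant under transverse translations and reflections. It therefore has real symmetric blocks $U(\theta)$, and on longitudinal bonds $t_b=t(y)$ depends only on $y$. Discarding the terms of the transverse bonds in \eqref{eq:E} gives
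\begin{equation}\label{eq:down}
J\ge\Av E^{\lambda,0}_\beta(U(\theta),t).
\end{equation}
From here on, $t$ denotes this stationary profile on $Y$.

When $\lambda=\gamma$ the form \eqref{eq:fiber} can be diagonalized. Put $\alpha_j=\pi j/L$ and $a_j=2\sin(\alpha_j/2)$. The vectors
\[
\psi_j(x)=\sqrt{2/L}\,\sin\alpha_jx,\qquad\chi_j(y)=\sqrt{2/L}\,\cos\alpha_jy\qquad(1\le j\le N),\qquad\chi_0=L^{-1/2}
\]
form orthonormal bases of $\mathbb R^N$ and $\mathbb R^Y$, and $G=\sum_{j\ge1}a_j\psi_j\chi_j^\T$. Let $\varphi_j=a_j^2+\beta^2$ and $\omega_j^2=\varphi_j+\nu^2$. Expand $h(y)=\sum_{n=0}^Nh_n\cos\alpha_ny$ on $Y$, and put
\[
U_{jk}=\psi_j^\T U\psi_k,\qquad z_{jk}=\sum_y\chi_j(y)h(y)\chi_k(y),\qquad z'_{jk}=\sum_x\psi_j(x)h(x)\psi_k(x).
\]
With the conventions $h_L=0$ and $h_{2L-n}=-h_n$,
\begin{equation}\label{eq:z}
z_{jk}=\tfrac12\bigl(h_{|j-k|}+h_{j+k}\bigr)\quad(j,k\ge1,\ j\ne k),\qquad z_{j0}=h_j/\sqrt2\quad(j\ge1).
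\end{equation}

The first term of \eqref{eq:fiber} is $\gamma\|UG-Gh\|^2$, where $h$ acts by multiplication. The $(j,k)$ entry of $UG-Gh$ in our bases is $a_kU_{jk}-a_jz_{jk}$, the first summand being absent for $k=0$. The maximum over $W$ is computed entry by entry. After symmetrizing in $j,k$ we obtain
\begin{equation}\label{eq:diag}
E^{\gamma,i}_\beta(U,h)=\frac\gamma2\sum_{n\ge1}a_n^2h_n^2+\sum_{j,k=1}^Nc^i_{jk}(U_{jk};z_{jk},z'_{jk}),
\end{equation}
where
\begin{gather*}
c^i_{jk}(v;z,z')=\frac\gamma2\bigl[(a_kv-a_jz)^2+(a_jv-a_kz)^2\bigr]+i\gamma\beta^2(v-z')^2+\rho_{jk}v^2,\\
\rho_{jk}=\frac{(a_j^2-a_k^2)^2}{2\gamma(\omega_j^2\varphi_k+\omega_k^2\varphi_j)}.
\end{gather*}

Put $\sigma=\sigma^i_{jk}=\frac\gamma2(a_j^2+a_k^2)+i\gamma\beta^2$, $\delta=\frac\gamma2(a_j-a_k)^2$ and $\rho=\rho_{jk}$. Then
\[
c^i_{jk}(v;z,z)=(\sigma+\rho)v^2-2(\sigma-\delta)vz+\sigma z^2 .
\]
Its minimum over $v$ is $m^i_{jk}z^2$, where
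\begin{equation}\label{eq:m}
m^i_{jk}=\frac{\delta(2\sigma-\delta)+\sigma\rho}{\sigma+\rho}.
\end{equation}
In particular $m^i_{jj}=0$, $m^0_{jk}\le m^1_{jk}$, and
\begin{equation}\label{eq:mbounds}
\frac{\sigma\rho}{\sigma+\rho}\le m^i_{jk}\le\min\{\sigma,\,2\delta+\rho\}.
\end{equation}
The term $2\delta+\rho$ will produce the Green--Kubo integrand, and the cap $\sigma$ will truncate it. Finally, define the \emph{multipliers}
\[
\mu^i_n(\beta)=\frac12\sum_{k=1}^{N-n}m^i_{k+n,k},\qquad\Lambda^i_n=\Av\mu^i_n(\beta).
\]

\subsection{Outline of proof of the limit theorem}\label{sec:outline}

The first lemma evaluates the multipliers. It shows in particular that discarding the transverse bonds in \eqref{eq:down} costs nothing to leading order.

\begin{lemma}\label{lem:mult}
For each fixed $n\ge1$ and $i\in\{0,1\}$ we have $\Lambda^i_n/\eps_N\to\bar\ell_n$. Moreover, for large $N$ and all $1\le n\le N$,
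\[
\Lambda^0_n+n^2/N\ge c\,\eps_Nn^{3/2}.
\]
\end{lemma}

By a \emph{test profile} we mean a function $h(s)=\sum_{n=0}^{n_0}h_n\cos\alpha_ns$, with $n_0$ fixed and coefficients bounded independently of $N$. Constants may depend on $n_0$ and on this bound.

\begin{lemma}\label{lem:upper}
If $h$ is a test profile with $h(\frac12)=1$ and $h(N+\frac12)=0$, then
\[
J/\eps_N\le\sum_{n=1}^{n_0}\bar\ell_nh_n^2+o(1).
\]
In particular $J\le C\eps_N$.
\end{lemma}

Write the stationary profile as $t(y)=\sum_{n=0}^Nt_n\cos\alpha_ny$. The exchanges alone give it some regularity, and they tie it to the temperature.

\begin{lemma}\label{lem:local}
We have
\[
\sum_nn^2t_n^2\le CNJ,\qquad\max_{x\in\Omega}\bigl|\E p_x^2-t(x_1+\tfrac12)\bigr|^2\le CJ\log N .
\]
\end{lemma}

In the anomalous regimes $NJ$ is unbounded. A better estimate is then needed to retain the boundary values in the limit.

\begin{lemma}\label{lem:compact}
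We have $\sum_nn^{3/2}t_n^2\le C$.
\end{lemma}

The last lemma is the counterpart of Lemma \ref{lem:upper}. No boundary values are imposed on $h$.

\begin{lemma}\label{lem:lower}
For every test profile $h$,
\[
J/\eps_N\ge\sum_{n=1}^{n_0}\bar\ell_n(2t_nh_n-h_n^2)-o(1).
\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $\bar Z=\sum_{n\text{ odd}}1/\bar\ell_n$. Since $\ell_n\ge\eps_Nn^{3/2}$, dominated convergence gives $\eps_NZ_N\to\bar Z$. We will use the identity $\cos\alpha_n(N+\frac12)=(-1)^n\cos(\alpha_n/2)$.

For the upper bound, take $h_0=\frac12$, $h_n=0$ for even $n\ge2$, and
\[
h_n=\frac1{\bar\ell_n}\Bigl(2\sum_{r\le n_0,\ r\text{ odd}}\frac{\cos(\alpha_r/2)}{\bar\ell_r}\Bigr)^{-1}\qquad(n\le n_0\text{ odd}).
\]
This profile has the required boundary values. Apply Lemma \ref{lem:upper}, let $N\to\infty$, and then let $n_0\to\infty$. We obtain
\begin{equation}\label{eq:limsup}
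\limsup J/\eps_N\le1/(4\bar Z).
\end{equation}

For the lower bound, Lemma \ref{lem:compact} and the Cauchy--Schwarz inequality give $\sum_{n>n_0}|t_n|\le Cn_0^{-1/4}$. Every subsequence therefore has a further subsequence along which $(t_n)_{n\ge1}$ converges in $\ell^1$ to some $(\tau_n)$. The boundary conditions read
\[
2\sum_{n\text{ odd}}t_n\cos\frac{\alpha_n}2=1,\qquad 2t_0+2\sum_{n\ge2\text{ even}}t_n\cos\frac{\alpha_n}2=1 .
\]
Hence $\sum_{n\text{ odd}}\tau_n=\frac12$. Apply Lemma \ref{lem:lower} with $h_n=\tau_n$ for $1\le n\le n_0$, and let $n_0\to\infty$. By Cauchy--Schwarz,
\[
\liminf J/\eps_N\ge\sum_{n\ge1}\bar\ell_n\tau_n^2\ge\frac1{\bar Z}\Bigl(\sum_{n\text{ odd}}\tau_n\Bigr)^2=\frac1{4\bar Z}.
\]
Together with \eqref{eq:limsup}, this proves that $4Z_NJ\to1$.

It also forces equality in the Cauchy--Schwarz inequality. Thus $\tau_n=1/(2\bar Z\bar\ell_n)$ for odd $n$ and $\tau_n=0$ for even $n$, and consequently $t_0\to\frac12$. Uniformly in $y$,
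\[
t(y)=\frac12+\frac1{2\bar Z}\sum_{n\text{ odd}}\frac{\cos\alpha_ny}{\bar\ell_n}+o(1).
\]
The sequence $(1/(Z_N\ell_n))_n$ converges in $\ell^1$ to $(1/(\bar Z\bar\ell_n))_n$, and $J\log N\to0$. The assertion about $\E p_x^2$ now follows from Lemma \ref{lem:local}. \qed

\section{Computation of the multipliers}\label{sec:mult}

This section proves Lemma \ref{lem:mult}. We first bound the individual terms, then sum over the longitudinal wave number, and finally average over the transverse one.

\subsection{General technique}

Fix $n$ and a pair $(j,k)=(k+n,k)$. Put
\[
\xi=\alpha_n,\qquad u=\alpha_k+\xi/2,\qquad f=4\sin^2(u/2)+\beta^2,\qquad\varpi^2=\beta^2+\nu^2 .
\]
We have the identities
\begin{equation}\label{eq:trig}
a_j-a_k=4\sin\frac\xi4\cos\frac u2,\qquad a_j^2-a_k^2=4\sin\frac\xi2\,\sin u .
\end{equation}
If $k\ge n$, then $\varphi_j$ and $\varphi_k$ are both comparable to $f$. Hence
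\begin{equation}\label{eq:rho}
\rho\asymp\frac{\xi^2\sin^2u}{f(f+\nu^2)},\qquad m^1_{jk}\le C\xi^2+C\min\Bigl\{u^2+\beta^2,\frac{\xi^2}{u^2+\varpi^2}\Bigr\}.
\end{equation}
If $k<n$, then $\sigma\le C(\xi^2+\beta^2)$ and $\rho\le C\xi^4/\beta^4$. Since $\min\{\beta^2,\xi^4/\beta^4\}\le\xi^{4/3}$, this gives
\begin{equation}\label{eq:corner}
m^1_{jk}\le C\xi^{4/3}.
\end{equation}
The terms with $k<n$ thus contribute at most $CN\xi^{7/3}$ to $\mu^i_n(\beta)$.

\subsection{A single transverse mode}

Define
\[
F_\beta(u)=\gamma\cos^2\frac u2+\frac{\sin^2u}{\gamma f(f+\nu^2)},\qquad\kappa(\beta)=\frac1\pi\int_0^\pi F_\beta(u)\,du .
\]
When $\nu=0$ and $\beta>0$, an elementary integration gives
\begin{equation}\label{eq:kbeta}
\kappa(\beta)=\frac\gamma2+\frac1{4\gamma}\Bigl(\frac{2+\beta^2}{\beta\sqrt{4+\beta^2}}-1\Bigr)=\frac1{4\gamma\beta}+O(1).
\end{equation}
In all cases with $\varpi>0$ we have $\kappa(\beta)\asymp1/\varpi$.

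\begin{proposition}\label{prop:line}
The following hold for $i=0,1$.
\begin{enumerate}
\item For fixed $n$ and all $\beta$, $\ \mu^i_n(\beta)\le C_nN^{-1}\min\{\sqrt N,1/\varpi\}$.
\item Uniformly over $n\le\log^2N$ and over $\beta$ with $\varpi^2\ge N^{-1}\log^3N$,
\[
\mu^i_n(\beta)=(1+o(1))\,\frac{\pi^2n^2}{2N}\,\kappa(\beta).
\]
\item Let $\nu=0$. For fixed $n$,
\[
\mu^i_n(0)\sim\frac{\pi^{3/2}n^{3/2}}{4\sqrt{2\gamma N}}.
\]
Moreover, $\mu^i_n(0)\ge c\,n^{3/2}N^{-1/2}$ whenever $\alpha_n\le\frac14$ and $N$ is large.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The minimum in \eqref{eq:rho} is at most $\xi^2/(u^2+\varpi^2)$, whose sum over $k$ is at most $CN\xi^2/\varpi$. The same minimum is also at most $\min\{\xi,\xi^2/u^2\}$, whose sum is at most $CN\xi^{3/2}$. The remaining terms in \eqref{eq:rho} and \eqref{eq:corner} contribute $O(1/N)$.

(2) In the stated range, $\xi/\varpi^2\to0$ and $\xi/\varpi\to0$ uniformly. Fix a small $\eta>0$. By \eqref{eq:rho} and \eqref{eq:corner}, the terms with $u\le\eta\varpi$ contribute at most $(C\eta+o(1))N\xi^2/\varpi$.

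For $u>\eta\varpi$ we have $\xi/u\to0$ and $\sigma\ge cu^2$. Therefore
\[
\frac\delta\sigma\le\frac{C\xi^2}{u^2}\to0,\qquad\frac\rho\sigma\le\frac{C\xi^2}{f(f+\nu^2)}\le\frac{C\xi^2}{\eta^2\varpi^4}\to0 .
\]
By \eqref{eq:m} and \eqref{eq:trig},
\[
m^i_{jk}=(1+o(1))(2\delta+\rho)=(1+o(1))\,\xi^2F_\beta(u).
\]

The function $F_\beta$ is at most $C/\varpi^2$. Being a rational function of $\cos u$ of bounded degree, it has a bounded number of intervals of monotonicity. Its Riemann sum over the values of $u$ in question, which have mesh $\pi/L$, thus differs from $\int_0^\pi F_\beta$ by at most $C\eta/\varpi+C\xi/\varpi^2$. Since $\kappa(\beta)\asymp1/\varpi$ and $\eta$ is arbitrary, we get $\mu^i_n(\beta)=(1+o(1))\frac12L\xi^2\kappa(\beta)$.

(3) Put $u=v\sqrt\xi$. Uniformly for $v$ in compact subsets of $(0,\infty)$, we have $\sigma\sim\gamma\xi v^2$, $\rho\sim\xi/(\gamma v^2)$ and $\delta=O(\xi^2)$. Thus
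\[
\frac{m^i_{jk}}\xi\to\frac{\gamma v^2}{1+\gamma^2v^4}.
\]
By \eqref{eq:rho} and \eqref{eq:corner}, the terms are dominated by $C\xi\min\{v^2,v^{-2}\}$, apart from errors whose sum is $O(1/N)$. The mesh in $v$ is $\pi/(L\sqrt\xi)$, which tends to $0$. Hence
\[
\mu^i_n(0)\sim\frac{L\xi^{3/2}}{2\pi}\int_0^\infty\frac{\gamma v^2\,dv}{1+\gamma^2v^4}=\frac{L\xi^{3/2}}{4\sqrt{2\gamma}} .
\]

For the uniform bound, keep only the $k$ with $\sqrt\xi\le\alpha_k\le2\sqrt\xi$. There are at least $cN\sqrt\xi$ of them. For each we have $\sigma\asymp\rho\asymp\xi$, so $m^i_{jk}\ge c\xi$ by \eqref{eq:mbounds}.
\end{proof}

\subsection{The average over transverse modes}

\begin{proof}[Proof of Lemma \ref{lem:mult}]
If $\nu>0$, part (2) of Proposition \ref{prop:line} applies to every $\theta$, and $\Av\kappa(\beta)\to\kappa$. This proves the first assertion in that case.

Now let $\nu=0$. By part (3), the mode $\theta=0$ contributes $(1+o(1))A_Nn^{3/2}$ to $\Lambda^i_n$. For $\theta\ne0$ we have $\beta\asymp|\theta|$. By part (1) and comparison with an integral, these modes contribute at most
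\[
\frac{C_n}N\int_{[-\pi,\pi]^{d-1}}\min\{\sqrt N,|\theta|^{-1}\}\,d\theta\le C_n'B_N
\]
when $d\ge2$. They are absent when $d=1$. This proves the first assertion if $B=0$.

Suppose that $B>0$, so that $A_N\le CB_N$. If $d\ge3$, this forces $M\to\infty$. The modes with $0<|\theta|\le\eta$ contribute at most $C_n\eta/N$. By part (2), the others give a Riemann sum for \eqref{eq:GK} over the region $|\theta|>\eta$. Letting $\eta\to0$, we find that the nonzero modes contribute $(1+o(1))B_Nn^2$.

If $d=2$, then $M\ge c\sqrt N/\log N$. Put $\beta_0=N^{-1/2}\log^{3/2}N$. By part (1), the modes with $0<\beta<\beta_0$ contribute at most $C_nN^{-1}\log\log N$. For the remaining modes, \eqref{eq:kbeta} gives
\[
\frac1M\sum_{\theta:\,\beta\ge\beta_0}\kappa(\beta)=\frac1{4\pi\gamma}\log\frac1{\max\{\beta_0,1/M\}}+O(1)\sim\frac{\log N}{8\pi\gamma}.
\]
This is the window that carries the logarithm. By part (2), its contribution to $\Lambda^i_n$ is $(1+o(1))B_Nn^2$, uniformly in $n\le\log^2N$. The first assertion is proved.

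For the second assertion, suppose first that $A>0$, so that $\eps_N\le CA_N$. When $\alpha_n\le\frac14$, use the mode $\theta=0$ and part (3). Otherwise $n^2/N\ge c\,n^{3/2}N^{-1/2}\ge c\,\eps_Nn^{3/2}$.

Suppose next that $A=0$, so that $B=1$. If $\nu>0$ or $d\ge3$, then $\eps_N\le C/N$ and the term $n^2/N$ suffices. If $\nu=0$ and $d=2$, the window gives the bound for $n\le\log^2N$. For larger $n$ we have $n^2/N\ge n^{3/2}N^{-1}\log N$.
\end{proof}

\section{Additional proofs}

\subsection{Proofs of Propositions \ref{prop:steady} and \ref{prop:min}}\label{sec:props}

For a solution whose initial law has finite second moments, let $U$, $V$ and $W$ be the expectations of $pp^\T$, $qq^\T$ and $qp^\T$. An exchange across $b$ maps $p$ to $(I-u_bu_b^\T)p$. It\^o's formula therefore gives the closed system
\begin{equation}\label{eq:moments}
\begin{aligned}
\dot V&=W+W^\T,\qquad\dot W=U-V\Phi-W\Gamma,\\
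\dot U&=-\Phi W-W^\T\Phi-\sum_bw_b\bigl[(U-t_bI)u_bu_b^\T+u_bu_b^\T(U-t_bI)\bigr].
\end{aligned}
\end{equation}
Here $t_b=\frac12u_b^\T Uu_b$ on interior bonds, and $t_b$ is the bath temperature on boundary bonds.

Consider a stationary solution of \eqref{eq:moments} with $U$ and $V$ symmetric. The first equation says that $W$ is antisymmetric. The second gives $V=(U-W\Gamma)\Phi^{-1}$, and the symmetry of $V$ becomes
\begin{equation}\label{eq:EL1}
[\Phi,U]=\Phi W\Gamma+\Gamma W\Phi .
\end{equation}
The third becomes
\begin{equation}\label{eq:EL2}
[\Phi,W]+\sum_bw_b\bigl[(U-t_bI)u_bu_b^\T+u_bu_b^\T(U-t_bI)\bigr]=0 .
\end{equation}

The form $\Tr(W^\T\Phi W\Gamma)$ is positive definite, and \eqref{eq:EL1} says exactly that $W$ is the maximizer in \eqref{eq:E}. Since $\langle W,[\Phi,U']\rangle=\langle[\Phi,W],U'\rangle$ for every $U'$, equation \eqref{eq:EL2} says that the derivative of $\mathcal E$ in $U$ vanishes. The formula for $t_b$ on interior bonds says the same of the derivative in $t_b$. As $\mathcal E$ is convex, $(U,t)$ minimizes $\mathcal E$ for the given boundary values.

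Suppose that the boundary values are $0$. Then the minimum is $0$, and any minimizer satisfies $(U-t_bI)u_b=0$ for all $b$. On interior bonds this means that $U$ commutes with every exchange, and hence with every permutation of $\Omega$. On boundary bonds it means that certain columns of $U$ vanish. Thus $U=0$ and $t=0$. It follows that minimizers are unique for any boundary values. It also follows that the only stationary solution of \eqref{eq:moments} with $T_L=T_R=0$ is $U=V=W=0$.

When $T_L=T_R=0$ the mean energy is nonincreasing, and it bounds all second moments. Limit points of the time averages of $(U,V,W)$ are stationary solutions, so they vanish. Hence the mean energy tends to $0$. The decay is exponential, since the system is linear and finite dimensional.

For general temperatures, the difference of two solutions driven by the same clocks and Brownian motions follows the zero temperature dynamics. Two such solutions therefore approach each other exponentially fast in mean square. The contraction principle in the quadratic Wasserstein distance gives a stationary law with finite second moments. It attracts every starting point and is thus unique. Its second moments are the unique stationary solution of \eqref{eq:moments}, so they are linear in $(T_L,T_R)$. For equal temperatures that solution is $(U,V,W)=(TI,T\Phi^{-1},0)$. This proves Proposition \ref{prop:steady}.

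Finally, let $T_L=1$ and $T_R=0$. The form $\mathcal E$ is homogeneous of degree $2$, and its derivatives in the free variables vanish at the minimizer. Euler's identity gives
\[
2\mathcal E(U,t)=\sum_{b\text{ left}}\frac{\partial\mathcal E}{\partial t_b}=2\lambda\sum_{x:\,x_1=1}(1-U_{xx})=2M^{d-1}J_N .
\]
This proves Proposition \ref{prop:min}. \qed

\subsection{Proofs of the remaining lemmas}\label{sec:lemmas}

We start with an estimate on the energy carried by the boundary bonds. It is what removes the restriction $\lambda=\gamma$.

Let $h$ be a test profile, and let $N$ be large. Let $U^h$ minimize $E^{\gamma,i}_\beta(\cdot,h)$, let $W^h$ be the corresponding maximizer in \eqref{eq:fiber}, and put $r^h_y=(U^h-h(y)I)u_y$. Define
\[
K_\partial(W)=\sum_{y\in\partial Y}|\Phi_\beta^{1/2}Wu_y|^2 .
\]
Then $K^\lambda=K^\gamma+(\lambda-\gamma)K_\partial$ and $\gamma K_\partial\le K^\gamma$. We claim that
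\begin{equation}\label{eq:bdry}
\sum_{y\in\partial Y}|r^h_y|^2+K_\partial(W^h)\le\frac CN\,E^{\gamma,i}_\beta(U^h,h).
\end{equation}

Indeed, $z_{jk}$ and $z'_{jk}$ vanish when $|j-k|>n_0$. By \eqref{eq:diag}, the entries of $U^h$ and $W^h$ vanish there too. Let $R$ be either $U^hG-Gh$ or $\Phi_\beta^{1/2}W^hG$. In the bases $(\psi_j)$ and $(\chi_k)$, each row of $R$ has at most $2n_0+1$ nonzero entries. Since $|\chi_k(y)|^2\le2/L$, each column $Re_y$ satisfies
\[
|Re_y|^2\le\frac{2(2n_0+1)}L\|R\|^2 .
\]
In both cases $\gamma\|R\|^2\le E^{\gamma,i}_\beta(U^h,h)$, because the maximum in \eqref{eq:fiber} equals $K^\gamma(W^h)$. This proves \eqref{eq:bdry}.

\begin{proof}[Proof of Lemma \ref{lem:upper}]
Take $i=1$. We bound the minimum of each term of \eqref{eq:diag}. The first sum is $O(N^{-2})$.

If $n_0<j+k<2L-n_0$, then $z_{jk}=z'_{jk}$. For $j\ne k$ their common value is $\frac12h_{|j-k|}$, and the diagonal terms have minimum $0$. These pairs contribute at most $\sum_n\mu^1_n(\beta)h_n^2$.

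Only boundedly many pairs remain. If $j+k\ge2L-n_0$, we still have $z_{jk}=z'_{jk}$, and $m^1_{jk}\le2\delta+\rho\le CN^{-2}$. If $j+k\le n_0$, the choice $U_{jk}=0$ costs at most $C(N^{-2}+\beta^2)$. The choice $U_{jk}=z'_{jk}$ costs at most $C(N^{-2}+N^{-4}\beta^{-4})$. The smaller of the two is $O(N^{-4/3})$. Therefore
\begin{equation}\label{eq:upgamma}
\Av E^{\gamma,1}_\beta(U^h,h)\le\sum_{n=1}^{n_0}\Lambda^1_nh_n^2+CN^{-4/3}.
\end{equation}

We now pass from $\gamma$ to $\lambda$. The first term of \eqref{eq:fiber} increases by at most $\lambda\sum_{\partial Y}|r^h_y|^2$. For the last term, completing the square gives
\[
\langle W,[\Phi_\beta,U^h]\rangle-K^\lambda(W)=K^\gamma(W^h)-K^\gamma(W-W^h)+(\gamma-\lambda)K_\partial(W).
\]
Since $\gamma-\lambda<\gamma$, we have
\[
(\gamma-\lambda)K_\partial(W)\le\gamma K_\partial(W-W^h)+CK_\partial(W^h).
\]
The last term of \eqref{eq:fiber} thus increases by at most $CK_\partial(W^h)$. By \eqref{eq:bdry},
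\[
E^{\lambda,1}_\beta(U^h,h)\le(1+C/N)\,E^{\gamma,1}_\beta(U^h,h).
\]
Combine this with \eqref{eq:up}, \eqref{eq:upgamma} and Lemma \ref{lem:mult}, and note that $N^{-4/3}=o(\eps_N)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Fix a line of sites parallel to the first axis and identify it with $\{1,\dots,N\}$. In this proof $U_{x,x'}=\E p_xp_{x'}$ for sites on the line, and $U_{x,x'}=0$ if an index is $0$ or $L$. Let $R_{x,y}$ be the entry at $x$ of $(U-t(y)I)u_y$, with $R_{0,y}=R_{L,y}=0$. All lines contribute equally to \eqref{eq:E}, so
\[
\sum_{x,y}R_{x,y}^2\le CJ .
\]

For $1\le x\le N$, expanding the entries gives
\[
t(x+\tfrac12)-t(x-\tfrac12)=R_{x,x+1/2}+R_{x,x-1/2}-R_{x-1,x+1/2}-R_{x+1,x-1/2}.
\]
The sum of the squares of the left sides is $\frac L2\sum_na_n^2t_n^2$. This proves the first bound.

Next, $U_{x,x}-t(x+\frac12)=U_{x,x+1}-R_{x,x+1/2}$. It remains to show that $U_{x,x+1}^2\le CJ\log N$ for $x<N$. We use the standard method of random paths.

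Start at $(x,x+1)$. At each step, either lower the first index or raise the second, according to P\'olya's urn. After $r$ steps the position is then uniform among $r+1$ points. Stop when an index reaches $0$ or $L$, which takes at most $N$ steps. At that point $U$ vanishes.

Along each edge, the increment of $U$ is an entry of $R$ up to sign, and distinct edges give distinct entries. Step $r+1$ uses one of at most $2(r+1)$ edges, each with probability at most $1/(r+1)$. Average the telescoping sum over the path and apply Cauchy--Schwarz. This gives
\[
U_{x,x+1}^2\le\sum_{r<N}\frac2{r+1}\,\sum_{x',y}R_{x',y}^2\le CJ\log N.\qedhere
\]
\end{proof}

For the last two proofs, let $Q_\beta(h)=\min_UE^{\gamma,0}_\beta(U,h)$ and $Q=\Av Q_\beta$. By \eqref{eq:z} and \eqref{eq:diag},
\begin{equation}\label{eq:Q}
Q(h)=\frac\gamma2\sum_{n\ge1}a_n^2h_n^2+\frac14\Av\sum_{j\ne k}m^0_{jk}\bigl(h_{|j-k|}+h_{j+k}\bigr)^2 .
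\end{equation}
The terms $h_{|j-k|}$ alone would give $\sum_n\Lambda^0_nh_n^2$. The terms $h_{j+k}$ describe reflection at the walls. They are controlled by the bound
\begin{equation}\label{eq:reflect}
m^0_{jk}\le C\alpha_n^2\qquad\text{if }j+k=n\text{ or }j+k=2L-n,\quad1\le n\le N.
\end{equation}
For $j+k=n$, or for $\alpha_n\ge1$, this follows from $m^0_{jk}\le\sigma^0_{jk}$. In the remaining case $\alpha_j,\alpha_k\ge\pi-1$ and $|j-k|\le n$, so $2\delta+\rho\le C\alpha_n^2$.

\begin{proof}[Proof of Lemma \ref{lem:compact}]
The weights $w_y$ are comparable to $\gamma$, and $K^\lambda$ is comparable to $K^\gamma$. Hence $E^{\lambda,0}_\beta\ge cE^{\gamma,0}_\beta$, and \eqref{eq:down} gives $Q(t)\le CJ$. For each $n$, at most $2n$ pairs occur in \eqref{eq:reflect}. By \eqref{eq:Q} and Lemma \ref{lem:local},
\[
\sum_n\Lambda^0_nt_n^2\le2Q(t)+C\sum_n\frac{n^3}{N^2}\,t_n^2\le CJ .
\]
Using Lemma \ref{lem:local} again, and then Lemma \ref{lem:upper}, we obtain
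\[
\sum_n(\Lambda^0_n+n^2/N)\,t_n^2\le CJ\le C\eps_N .
\]
The second assertion of Lemma \ref{lem:mult} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
Take $i=0$, and write $U=U(\theta)$ and $r_y=(U-t(y)I)u_y$. We use $|r_y|^2\ge2r_y\cdot r^h_y-|r^h_y|^2$ and choose $W=W^h$ in \eqref{eq:fiber}. This gives
\begin{equation}\label{eq:dual}
E^{\lambda,0}_\beta(U,t)\ge\sum_yw_y\bigl(2r_y\cdot r^h_y-|r^h_y|^2\bigr)+\langle W^h,[\Phi_\beta,U]\rangle-K^\lambda(W^h).
\end{equation}

Suppose that $\lambda$ is replaced by $\gamma$ on the right side. It then becomes twice the $E^{\gamma,0}_\beta$-inner product of $(U,t)$ and $(U^h,h)$, minus $E^{\gamma,0}_\beta(U^h,h)$. Since $U^h$ is a minimizer, that inner product does not depend on $U$. It equals $Q_\beta(t,h)$, the polarization of $Q_\beta$.

The replacement changes only boundary terms. By \eqref{eq:bdry} and the bound $\lambda\sum_{\partial Y}|r_y|^2\le E^{\lambda,0}_\beta(U,t)$, the change is at most
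\[
C\bigl(E^{\lambda,0}_\beta(U,t)\,Q_\beta(h)/N\bigr)^{1/2}+CQ_\beta(h)/N .
\]
We have $J\le C\eps_N$. We also have $Q(h)\le C\eps_N$, by \eqref{eq:Q}, \eqref{eq:reflect} and Lemma \ref{lem:mult}. Average \eqref{eq:dual} over $\theta$, and use \eqref{eq:down} and Cauchy--Schwarz. We obtain
\begin{equation}\label{eq:JQ}
J\ge2Q(t,h)-Q(h)-C\eps_NN^{-1/2}.
\end{equation}

It remains to evaluate $Q(t,h)$ from \eqref{eq:Q}. Only pairs with $|j-k|\le n_0$ contribute. For each $n$, boundedly many of these occur in \eqref{eq:reflect}. Consequently, by Lemma \ref{lem:local},
\[
\sum_na_n^2t_n^2+\Av\sum_{0<|j-k|\le n_0}m^0_{jk}\,t_{j+k}^2\le C\sum_n\alpha_n^2t_n^2\le\frac{CJ}N\le\frac{C\eps_N}N .
\]
The same expression for $h$ is $O(N^{-2})$, which is also $O(\eps_N/N)$. The sums $\sum_n\Lambda^0_nt_n^2$ and $\sum_n\Lambda^0_nh_n^2$ are $O(\eps_N)$. Cauchy--Schwarz now gives
\[
Q(t,h)=\sum_{n=1}^{n_0}\Lambda^0_nt_nh_n+O(\eps_NN^{-1/2}),\qquad Q(h)=\sum_{n=1}^{n_0}\Lambda^0_nh_n^2+O(\eps_NN^{-1/2}).
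\]
Insert these in \eqref{eq:JQ}. The coefficients $t_n$ with $n\ge1$ are bounded by Lemma \ref{lem:compact}, so Lemma \ref{lem:mult} finishes the proof.
\end{proof}

\end{document}
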